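\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\i}{\mathrm{i}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\su}{\mathsf{u}}

\title[Recovery of a nonlinearity from echoes at a single point]{Recovery of a nonlinearity in the semilinear wave equation from echoes at a single point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the recovery of an odd nonlinearity $f(x,u)$, compactly supported in $x$, in the equation $u_{tt}-\Delta u+f(x,u)=0$ in three space dimensions. A single motionless antenna outside the medium emits spherical waves with arbitrary time profiles and records the scattered wave at its own location. We prove that these echoes determine $f(x,u)$ for all $x$ and $u$, up to an orthogonal transformation fixing the antenna. We assume that $f$ is not linear in $u$, and that it either behaves like a power for large $u$, or has a nonlinear part with separated variables starting at the cubic order. The linear part of $f$ is an arbitrary unknown potential, and the set where $f$ is nonlinear can be arbitrarily small. For such media we also obtain uniqueness in the point source backscattering problem and in the problem with one source location. Both problems are open for linear media.
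\end{abstract}
\maketitle

\section{Introduction}
Let a point source at the origin drive the semilinear wave equation
\begin{equation}\label{eq}
u_{tt}-\Delta u+f(x,u)=4\pi g(t)\delta(x),\quad (t,x)\in\R\times\R^3,\qquad u=0\ \text{ for }t\ll0 .
\end{equation}
The function $f$ is smooth, and its support in $x$ is compact and away from the source.

We ask how much of $f$ can be found by listening at the source. The input and the output are then scalar functions of time, and nothing is moved or scanned. Rotating or reflecting the medium about the origin does not change the echoes. We show that for two large classes of odd nonlinearities there is no other ambiguity. The result is new already for the Kerr medium
\begin{equation}\label{kerr}
f(x,u)=q(x)u+\alpha(x)u^3,\qquad \alpha\not\equiv0,
\end{equation}
where both $q$ and $\alpha$ are unknown. We impose no sign, smallness or genericity condition on them, and their supports need not meet.

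Most work on inverse problems for nonlinear waves follows \cite{KLU,LUW}. Several small waves are sent from different places, and their interaction reveals the Taylor coefficients of $f$ at $u=0$. S\'a Barreto and Stefanov \cite{SS} used oscillatory plane waves of amplitude $\sim1$ and recovered any odd $f$ for all $u$. They read the X-ray transform of an effective potential from the transmitted wave, so they illuminate the medium from all directions and observe the whole exit wave. Tzou \cite{Tz} and Nursultanov, Oksanen and Tzou \cite{NOT} showed that one receiver is enough to find the geometry behind a nonlinear wave equation, but their sources range over an open set. In each of these results the spatial resolution comes from the spatial extent of the apparatus.

For a linear medium $f=q(x)u$, our data reduce to one function of one variable, and their linearization at $q=0$ sees only the spherical means of $q$. Even two much richer sets of data are not known to determine a general smooth potential in $\R^3$. In the first, the antenna moves over a sphere around the medium. This is the point source backscattering problem, see \cite{RU}. In the second, the source is fixed and the receivers surround the medium, see \cite{KLN}, and \cite{RS} for the plane wave version.

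Our idea is to make the medium supply the missing apparatus. A strong, rapidly varying wave acts on a weak one as a potential $a(t-|x|)V(x)$, where we control $a$ but do not know $V$. This is the effective potential of \cite{SS}. A strong wave can also generate a zeroth harmonic, which in \cite{SS} is an obstacle to the recovery. Here it produces new potentials $V$. We show that the resulting family is rich enough to imitate a modulation $a(t)b(x)$, which does not travel. The echoes are then inner products in $L^2(\R^3)$, and two media with the same echoes are linked by an intertwining operator. We prove that the kernel of this operator contains the graph of an isometry in its support.

\smallskip
\textbf{Setup and main results.}
A \emph{medium} is a real function $f\in C^\infty(\R^3\times\R)$, odd in $u$, which vanishes for $x$ outside a compact convex set $K$ not containing the antenna. Set $r=|x|$. For real $g\in C_0^\infty(\R)$, we write the solution of \eqref{eq} as
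\[
u=\frac{g(t-r)}{r}+w .
\]
The scattered wave $w$ is continuous, and it exists in a maximal region $t-r<T(g)\le\infty$, see the appendix. We measure the \emph{echo}
\[
\Lambda_f(g)(t)=w(t,0),\qquad t<T(g).
\]
We write $\Lambda_{f_1}=\Lambda_{f_2}$ if, for every $g$, the two echoes agree for as long as both are defined.

We consider media of power type and media with separated variables.
\begin{itemize}
\item[(P)] Either $f$ is linear in $u$, or there are $\mu\in\R$ and a smooth $\alpha\not\equiv0$ such that
\[
u^{-\mu}\p_u^2f(x,u)\to\alpha(x),\qquad u^{-\mu}\p_u^kf(x,u)\to0\quad\text{for each }k\ge3,
\]
uniformly in $x$ as $u\to+\infty$.
\item[(S)] $f=q(x)u+\alpha(x)F(u)$, where $F$ is smooth and odd, $F'(0)=0$ and $F'''(0)\ne0$.
\end{itemize}
Class (P) contains all odd polynomials in $u$ with variable coefficients, as well as saturable laws like $q(x)u+\alpha(x)u^3/(1+u^2)$. It does not restrict $f$ on any bounded range of $u$. Class (S) does not restrict the growth, and it contains the sine-Gordon and sinh-Gordon laws. Neither $\mu$ nor $F$ is assumed to be known.

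\begin{theorem}\label{thm_main}
Let $f_1$, $f_2$ be media, both of class {\rm(P)} or both of class {\rm(S)}, and assume $\p_u^2f_1\not\equiv0$. Then $\Lambda_{f_1}=\Lambda_{f_2}$ if and only if there is $\gamma\in O(3)$ such that
\[
f_2(x,u)=f_1(\gamma x,u)\qquad\text{for all }x\in\R^3,\ u\in\R .
\]
\end{theorem}

More receivers remove the ambiguity, while the source stays where it is.

\begin{theorem}\label{thm_source}
Let $f_1$, $f_2$ be as in Theorem~\ref{thm_main}, with the same set $K$, and let $Y\subset\R^3\setminus K$ be open and nonempty. Suppose that for every $g$ the two scattered waves agree on $Y$ for as long as both exist. Then $f_1=f_2$.
\end{theorem}

Moving the antenna removes it as well. Only one position is active in each experiment.

\begin{theorem}\label{thm_back}
Let $f_1$, $f_2$ be as in Theorem~\ref{thm_main}, except that $K$ is now any closed ball. Let $Y$ be a nonempty open subset of a sphere containing $K$ in its interior. Suppose that for each $x_0\in Y$ the two media give the same echoes to an antenna at $x_0$. Then $f_1=f_2$.
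\end{theorem}

In particular, any nonzero amount of Kerr material, of unknown shape and position in $K$, makes an arbitrary potential $q$ identifiable in both problems.

In section~\ref{sec_pulses} we reduce the problem to a linear equation with modulated potentials. In section~\ref{sec_static} we construct the modulations which do not travel. The theorems are proved in section~\ref{sec_inverse}. Section~\ref{sec_remarks} lists extensions and limitations, and section~\ref{sec_discussion} discusses related work and the origin of our tools. The appendix treats solvability and averaging.

\section{Strong pulses. Reduction to a linear equation}\label{sec_pulses}

\subsection{Heuristic arguments}
In the Kerr medium \eqref{kerr}, a fast wave $g(t-r)/r$ with local mean square $a(t-r)/r^2$ adds $3a(t-r)\alpha/r^2$ to the potential seen by a weak wave. This modulation travels outward. Reciprocity turns it into one which travels inward, and the antenna cannot emit that. Suppose, however, that we could also multiply the potential by functions of $r$. Sums of products $a(t-r)\Phi(r)$ approximate any $a(t)$, and such modulations are preserved by reciprocity. We will generate the functions of $r$ in several steps. Since the media are unknown, every step has to be the same operation on the data in both of them.

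\subsection{Notation}
We regard a pair of functions on $\R^3$, one for each medium, as a function on the disjoint union $X$ of two copies of $\R^3$. A formula without the index $j=1,2$ is meant in each copy, and $K=K_1\sqcup K_2$. Set
\[
x=r\omega,\quad \theta=t-r,\quad q=f_u(x,0),\quad H=-\Delta+q,\quad \cD=\p_r+1/r .
\]
With $\Box=\p_t^2-\Delta$, we have
\begin{equation}\label{box}
\Box\big(a(\theta)\zeta(x)\big)=2a'(\theta)\cD\zeta-a(\theta)\Delta\zeta .
\end{equation}
Fix $r_0>0$ with $r>2r_0$ on $K$. Let $Y_0$ be either $\{0\}$ or the ball $\{r<r_0\}$. Our standing assumption is the following.
\begin{itemize}
\item[(D)] For every $T$ there is $T'\ge T$ such that $w_1=w_2$ on $(-\infty,T]\times Y_0$ for every $g$ for which both solutions exist in $\theta\le T'$.
\end{itemize}
If $\Lambda_{f_1}=\Lambda_{f_2}$, then (D) holds with $Y_0=\{0\}$.

\subsection{Perturbations which keep the echoes equal}
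A \emph{term} is a real function $N(x,u)\in C^\infty(X\times\R)$ vanishing for $r\le r_0$. Terms converge if each of their Taylor coefficients at $u=0$ converges locally uniformly in $x$. Let $k\ge1$, and let $M_1,\dots,M_k$ be finite sums of products $a(\theta)N(x,u)$, where $a\in C_0^\infty(\R)$ and $N$ is a term. For $g_0\in C_0^\infty(\R)$, consider
\begin{equation}\label{formal}
\Box u+f(x,u)+\sum_{i=1}^k\eps_iM_i(\theta,x,u)=4\pi\eps_0g_0(t)\delta(x),\qquad u=0\ \text{ for }t\ll0 .
\end{equation}
This equation has a unique solution as a formal power series in $\eps_0,\dots,\eps_k$ with no constant term. Indeed, each coefficient solves a linear equation with the operator $\Box+q$, whose source is built from the earlier coefficients. Take the coefficient of $\eps_0\eps_1\cdots\eps_k$ and restrict it to $\R\times Y_0$. We denote the difference of its values in the two media by $\cE(M_1,\dots,M_k)$. This is a symmetric multilinear expression.

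Fix $g_0$, a time $T$, and a bounded interval containing the supports of the $a_i$. Only a bounded set of points $x$ affects $\cE$ for $t\le T$. Applying \eqref{basic} and Gronwall's inequality to the coefficients one after another, we get
\begin{equation}\label{L1}
|\cE(a_1N_1,\dots,a_kN_k)|\le C\prod_{i=1}^k\|a_i\|_{L^1}\|N_i\|,\qquad t\le T .
\end{equation}
Here $\|N\|$ is the supremum of $|\p_u^lN(x,0)|$ over $l\le k$ and over that bounded set.

Call $a_1,\dots,a_k$ \emph{separated} if their supports lie in disjoint closed intervals. A multilinear expression in the $a_i$ satisfying \eqref{L1} vanishes identically once it vanishes for separated $a_i$. To see this, split each $a_i$ by a partition of unity into $O(1/\delta)$ pieces of length $O(\delta)$. There are $O(\delta^{1-k})$ choices of pieces which are not separated, and each contributes $O(\delta^k)$.

A set of terms is \emph{silent} if $\cE(a_1N_1,\dots,a_kN_k)=0$ for all $k$, $g_0$, $a_i$, and all $N_i$ in the set.

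\begin{lemma}\label{lem_pulses}
The terms $N_p=f(x,u+p/r)-f(x,u)$, $p\in\R$, form a silent set.
\end{lemma}

\begin{proof}
By multilinearity we may take the $a_i$ separated and nonnegative. Let $M_i=a_iN_{p_i}$. By Proposition~\ref{pr_av}, equation \eqref{formal} has a true solution in $\theta\le T'$ for small $\eps$, and it depends smoothly on $\eps$. If all $\eps_i\ge0$, its scattered wave is a pointwise limit of scattered waves for \eqref{eq}, with the same inputs in both media. By (D), the two solutions agree on $(-\infty,T]\times Y_0$ for such $\eps$. Hence so do their Taylor coefficients at $\eps=0$.
\end{proof}

By Zorn's lemma there is a maximal silent set $\cN$ containing all $N_p$. By multilinearity and \eqref{L1}, it is a linear space, closed under convergence of terms. The next lemma shows that a term independent of $u$, that is, a rectified source, produces new terms.

\begin{lemma}\label{lem_shift}
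Let $\zeta\in C^\infty(X)$ be real and vanish for $r\le r_0$. If $\cD\zeta\in\cN$, then $\zeta\,\p_uN\in\cN$ for every $N\in\cN$.
\end{lemma}

\begin{proof}
Let $u$ solve \eqref{formal}, set $v=a(\theta)\zeta$, and let $\eps$ be one more parameter. Modulo $\eps^2$, the series $u-\eps v$ solves \eqref{formal} with
\[
\eps(\Box v+vf_u)+\sum_i\eps\eps_i\,v\,\p_uM_i
\]
added to the left-hand side. Its coefficient of $\eps\eps_0\cdots\eps_k$ is zero. Setting $N^\zeta=\zeta f_u-\Delta\zeta$ and using \eqref{box}, we obtain
\begin{equation}\label{ward}
\cE(2a'\cD\zeta+aN^\zeta,M_1,\dots,M_k)+\sum_i\cE(M_1,\dots,a\zeta\,\p_uM_i,\dots,M_k)=0 .
\end{equation}
This holds for $k=0$ as well.

We claim that $\cN\cup\{N^\zeta\}$ is silent. Use induction on the number of arguments of $\cE$ occupied by $N^\zeta$. We may assume that the profiles are separated. Then the sum in \eqref{ward} vanishes, so we can replace one argument $aN^\zeta$ by $-2a'\cD\zeta$. This proves the claim, and $N^\zeta\in\cN$ by maximality.

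Apply the same induction to $\cN\cup\{\zeta\p_uN\}$. Given an argument $a_1\zeta\p_uN$, use \eqref{ward} with $M_1=a_1N$, choosing $a=1$ on $\supp a_1$ and $a=0$ on the supports of the other profiles. This replaces the given argument by two arguments built from $\cN$.
\end{proof}

\subsection{The linear data}
Let $C_q=\sup_X|q|$. For $\tau>\sqrt{C_q}$, set
\[
R(\tau)=(H+\tau^2)^{-1},\qquad G_\tau=e^{\tau r}R(\tau)e^{-\tau r} .
\]
Thus $G_\tau$ inverts $H+2\tau\cD$. A \emph{potential} is a complex function in $C^\infty(X)$ supported in $K$. A set of potentials is \emph{admissible} if
\begin{equation}\label{chain}
\big(G_{\tau_k}V_kG_{\tau_{k-1}}\cdots V_1G_{\tau_0}\delta\big)(y)\quad\text{is the same in both media}
\end{equation}
for all $k\ge1$, $y\in Y_0$, $\tau_i>\sqrt{C_q}$, and all $V_i$ in the set.

\begin{lemma}\label{lem_linear}
The potentials of the form $\p_uN(x,0)$, where $N\in\cN$ and $N(x,0)=0$, form an admissible set.
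\end{lemma}

\begin{proof}
Let $V_i=\p_uN_i(x,0)$ and $M_i=a_iN_i$. The solution of \eqref{formal} is divisible by $\eps_0$, so its part linear in $\eps_0$ solves a linear equation with the potential $q+\sum\eps_ia_iV_i$. Let $E$ and $E_q$ be the retarded inverses of $\Box$ and $\Box+q$. Up to a constant factor, the coefficient of $\eps_0\cdots\eps_k$ is the sum of
\begin{equation}\label{ordered}
E_q\,a_kV_k\,E_q\cdots a_1V_1\,E_q(g_0\delta)
\end{equation}
over all orderings of the indices. The operator $E_q$ is causal in $\theta$, see \eqref{retarded}. For separated profiles, at most one ordering therefore contributes. Hence \eqref{ordered} itself is the same on $\R\times Y_0$ in both media. It satisfies \eqref{L1}, so this holds for all $a_i\in C_0^\infty$, and by causality for all smooth $a_i$.

Take $a_i=e^{(\tau_i-\tau_{i-1})\theta}$, multiply by $e^{-\tau_k\theta}$ and integrate in $\theta$. The Laplace transform in $\theta$ turns $E_q$ into $G_\tau$, and we get \eqref{chain}. The integrals converge absolutely, because $E_q=\sum(-Eq)^nE$ is dominated by the positive operator $\sum C_q^nE^{n+1}$, whose Laplace transform in $t$ is $(-\Delta+\tau^2-C_q)^{-1}$.
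\end{proof}

The same domination bounds the kernel of $G_\tau$:
\begin{equation}\label{kernel}
|G_\tau(x,y)|\le\frac{e^{-\tau\ell+\sqrt{C_q}\,|x-y|}}{4\pi|x-y|},\qquad \ell=|x-y|+|y|-|x|\ge0 .
\end{equation}

Fix a maximal admissible set $\cP$ containing the potentials of Lemma~\ref{lem_linear}. Since $f$ is odd, $N_p+N_{-p}$ vanishes at $u=0$. Therefore
\begin{equation}\label{qp}
q^p-q\in\cP,\qquad\text{where } q^p(x)=f_u(x,p/r),\quad p\in\R .
\end{equation}

\section{Geometric optics. Modulations which do not travel}\label{sec_static}
The goal of this section is the following.

\begin{proposition}\label{pr_static}
There is a potential $b\ge0$, $b\not\equiv0$, such that
\[
b^l\,\Phi(r)\in\cP\qquad\text{for all integers } l\ge1\text{ and all }\Phi\in C^\infty(\R).
\]
In polar coordinates, $\{b_j>0\}=I\times\Sigma_j$, where $I$ is an open interval independent of $j$ and $\Sigma_j\subset S^2$ is open.
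\end{proposition}

\subsection{Two ways to produce new potentials}
As a function of one factor $V_i$, the expression in \eqref{chain} has the form $\int c'V_ic\,\d x$. The functions $c$, $c'$ are smooth near $K$ by elliptic regularity. We call such integrals matrix elements. They give the following criterion.

\smallskip
\emph{Suppose that the matrix elements of a potential $V$ are obtained from those of products $V_lG_{\tau_{l-1}}\cdots G_{\tau_1}V_1$, $V_i\in\cP$, by taking linear combinations and limits, in the same way for both media and for all $c$, $c'$. Then $V\in\cP$.}
\smallskip

Indeed, $\cP\cup\{V\}$ is admissible by induction on the number of factors in \eqref{chain} equal to $V$. In particular, $\cP$ is a complex linear space, and it contains every potential which is a uniform limit of its elements.

\begin{lemma}\label{lem_rules}\

{\rm(a)} Let $V$ be a real potential, and let $h$, $h'$ be smooth near $K$. If $V$, $Vh$, $Vh'\in\cP$, then $Vhh'\in\cP$.

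{\rm(b)} Let $V'$, $V''$ be potentials. Let $\psi$ be real and smooth near their supports, with $\d\psi\ne0$ on $\supp V'$. If $V'e^{\i\lambda\psi}$ and $V''e^{-\i\lambda\psi}$ are in $\cP$ for all $\lambda>0$, then
\[
\frac{V'V''}{|\nabla\psi|^2+2\i\sigma\p_r\psi}\in\cP\qquad\text{for all }\sigma\ge0 .
\]
\end{lemma}

\begin{proof}
(a) For smooth $c$ supported in $K$, set $\cI c=r^{-1}\int_0^r\rho\,c(\rho\omega)\,\d\rho$. Then $\cD\cI c=c$, so
\[
2\tau G_\tau c=\cI c-G_\tau H\cI c .
\]
The function $H\cI c$ is bounded. Also, $\ell>0$ for almost every $y$, and $\ell\ge2|y|-2|x|$. By \eqref{kernel}, $2\tau G_\tau c\to\cI c$ pointwise and boundedly on $K$ as $\tau\to\infty$. Taking such limits one at a time, starting from the right, we obtain the matrix elements of $Vh'\cI(V\cI)^kVh$ for all $k\ge0$.

Set $A=\int_0^rV(\rho\omega)\,\d\rho$, $\tilde c=rhc$ and $\tilde c'=rh'c'$. Only the values of $\tilde c$, $\tilde c'$ on $K$ matter, so we take them smooth and zero near the origin. Suppressing $\omega$, we write those matrix elements as
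\begin{equation}\label{volterra}
\int_{S^2}\int_0^\infty \tilde c'(r)V(r)\int_0^r\nu'\big(A(r)-A(\rho)\big)V(\rho)\tilde c(\rho)\,\d\rho\,\d r\,\d\omega
\end{equation}
with $\nu'(s)=s^k/k!$. By the Weierstrass theorem we may take any $\nu\in C^1(\R)$. The inner integral equals
\[
-\nu(0)\tilde c(r)+\int_0^r\nu\big(A(r)-A(\rho)\big)\p_\rho\tilde c\,\d\rho .
\]
Choose $\nu(s)=-e^{-ns^2}$ and let $n\to\infty$. For fixed $\rho$ and $\omega$, only countably many $r$ satisfy $A(r)=A(\rho)$ and $V(r)\ne0$. By dominated convergence, \eqref{volterra} tends to $\iint\tilde c'\tilde c\,V\,\d r\,\d\omega=\int c'Vhh'c\,\d x$.

(b) Let $\sigma>0$ and $\tau=\sigma\lambda$. Then
\[
e^{-\i\lambda\psi}(H+2\tau\cD)e^{\i\lambda\psi}=\lambda^2P_0+\lambda P_1+H,\qquad P_0=|\nabla\psi|^2+2\i\sigma\p_r\psi,
\]
where $P_1$ is a first order operator independent of $\lambda$. Set
\[
v_0=V'c/P_0,\qquad v_1=-P_1v_0/P_0,\qquad v_2=-(P_1v_1+Hv_0)/P_0 .
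\]
These functions are smooth and supported in $\supp V'$, and
\[
(H+2\tau\cD)\big[e^{\i\lambda\psi}(v_0+\lambda^{-1}v_1+\lambda^{-2}v_2)\big]=\lambda^2V'e^{\i\lambda\psi}c+O(\lambda^{-1}).
\]
By \eqref{kernel}, $G_\tau$ is bounded on $L^\infty(K)$ uniformly in $\tau$. Hence
\[
\lambda^2V''e^{-\i\lambda\psi}G_\tau\big(V'e^{\i\lambda\psi}c\big)\to V'V''c/P_0\qquad\text{uniformly as }\lambda\to\infty .
\]
The case $\sigma=0$ follows by taking a limit.
\end{proof}

\subsection{A first family of potentials}
The assumptions (P) and (S) enter only in the next lemma.

\begin{lemma}\label{lem_first}
There are a real potential $V$ and a real function $m$, smooth near $K$, such that $Vm^k\in\cP$ for all $k\ge0$, and $\d m\ne0$ at some point where $V\ne0$.
\end{lemma}

\begin{proof}
Assume (P). Let $\mu$ be the largest exponent occurring in the two media. The limits in (P) hold on $X$ with this $\mu$, and $\alpha\not\equiv0$ in at least one copy. Set
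\[
V=r^{-1-\mu}\alpha,\qquad m=\int_0^rV(\rho\omega)\,\d\rho,\qquad \zeta_k=m^k/r .
\]
Then $\cD\zeta_{k+1}=(k+1)V\zeta_k$. The term $\p_pN_p=r^{-1}f_u(x,u+p/r)$ belongs to $\cN$. We claim that
\begin{equation}\label{zk}
\zeta_k\,r^{-1}f_{uu}(x,u+p/r)\in\cN\qquad\text{for all }k\ge0,\ p\in\R .
\end{equation}
For $k=0$ this term is $\p_p^2N_p$. Suppose \eqref{zk} holds for some $k$. Multiplying by $p^{-\mu}$ and letting $p\to+\infty$, we get $V\zeta_k\in\cN$. Lemma~\ref{lem_shift} with $\zeta=\zeta_{k+1}$ and $N=\p_pN_p$ then gives \eqref{zk} for $k+1$.

Since $f_{uu}$ is odd, the average of the terms \eqref{zk} for $p$ and $-p$ vanishes at $u=0$. By Lemma~\ref{lem_linear},
\[
\zeta_k\,r^{-1}f_{uuu}(x,p/r)=\p_p\big[\zeta_kf_{uu}(x,p/r)\big]\in\cP .
\]
Integrate from $0$ to $p$, multiply by $p^{-\mu}$ and let $p\to+\infty$. We obtain $Vm^k\in\cP$. Finally, $\p_rm=V$.

Assume (S). Write $F'(s)=s^2\phi(s)$, where $\phi$ is smooth and even and $\phi(0)\ne0$. By \eqref{qp}, $r^{-2}\alpha\,\phi(p/r)\in\cP$ for $p\ne0$, and so for $p=0$ as well. Set
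\[
V=r^{-2}\alpha\,\phi(0),\qquad m=\phi(p/r)/\phi(0).
\]
Lemma~\ref{lem_rules}(a) gives $Vm^k\in\cP$ for all $k$. If $\phi_j$ is not constant for some $j$ with $\alpha_j\not\equiv0$, we can choose $p$ so that $\p_rm\ne0$ at a point where $V\ne0$. Otherwise both media are polynomials in $u$, and (P) holds.
\end{proof}

\subsection{Proof of Proposition~\ref{pr_static}}
Take $V$ and $m$ from Lemma~\ref{lem_first}, and let $\Omega=\{V\ne0\}\subset X$. Let $W\subset\Omega$ and $B\subset\R^k$ be open and nonempty, $k\ge1$. We call a smooth map $\pi:W\to B$ \emph{accessible} if it is proper and
\[
V\chi(\pi)\in\cP\qquad\text{for all }\chi\in C_0^\infty(B).
\]
Here $\chi(\pi)$ is extended by zero outside $W$. A \emph{chart} of dimension $k$ is an accessible submersion onto a ball. By Ehresmann's theorem, the fibers of a chart are diffeomorphic compact manifolds without boundary. They may be disconnected, and they may meet both copies of $\R^3$.

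\emph{Step 1: adding a function.} Suppose $(\pi,h):W\to B\times J$ is accessible, where $J\subset\R$ is open and $\pi$ is a submersion. There are two cases.

(i) The differential of $(\pi,h)$ has rank $k+1$ somewhere. Then the image has interior points, so by Sard's theorem it contains a regular value. By properness, the restriction of $(\pi,h)$ over a small ball around that value is a chart of dimension $k+1$.

(ii) The function $h$ is locally constant on the fibers of $\pi$. Let $(z,c)$ be in the image. By properness, $c$ is an isolated value of $h$ on $\pi^{-1}(z)$. So there are $\delta>0$ and a small ball $B'\ni z$ such that $h$ takes no value with $\delta\le|h-c|\le2\delta$ over $B'$, and no value with $0<|h-c|<\delta$ over $z$. The restriction of $\pi$ to $\{\pi\in B',\ |h-c|<\delta\}$ is then a chart of dimension $k$. Its fiber over $z$ is $\{\pi=z,\ h=c\}$.

\emph{Step 2: charts exist.} The critical values of $m$ on $K$ form a compact null set, and $m(\Omega)$ has interior points. Choose an open interval $B\subset m(\Omega)$ free of those critical values, and set $h=V/|\nabla m|^2$ on $K\cap m^{-1}(B)$. By the Weierstrass theorem, $V\Phi(m)\in\cP$ for every smooth $\Phi$. Lemma~\ref{lem_rules}(b) with $\psi=m$, $V''=V$ and $\sigma=0$ gives, by induction on $l$,
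\[
V\chi(m)h^l\in\cP\qquad\text{for all }l\ge0,\ \chi\in C_0^\infty(B).
\]
The map $(m,h):\Omega\cap m^{-1}(B)\to B\times(\R\setminus0)$ is proper, because $h$ vanishes exactly where $V$ does. By the Weierstrass theorem it is accessible, and Step 1 produces a chart.

\emph{Step 3: an extremal chart.} Among the charts of the largest dimension $k$, choose one, $\pi:W\to B$, whose fibers have the fewest components. A smooth function of $\pi$ will be called \emph{basic}. Set
\[
Z=V^{-1}\p_r,\qquad \Gamma(\psi,\psi')=V^{-1}\nabla\psi\cdot\nabla\psi' .
\]
We claim that $Z\psi$ and $\Gamma(\psi,\psi')$ are basic whenever $\psi$ and $\psi'$ are.

Let $\cM$ be the space of $h\in C^\infty(W)$ with $V\chi(\pi)h\in\cP$ for all $\chi\in C_0^\infty(B)$. It contains $1$. It is closed under multiplication by basic functions and under locally uniform limits which are smooth. Let $\psi$ be a nonzero real linear function of $\pi$, and write $\Gamma=\Gamma(\psi,\psi)$, which vanishes nowhere. Lemma~\ref{lem_rules}(b) shows that
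\begin{equation}\label{alg}
\frac{hh'}{\Gamma+2\i\sigma Z\psi}\in\cM\qquad\text{for all }h,h'\in\cM,\ \sigma\ge0 .
\end{equation}
Iterating with $\sigma=0$, we get $hh'\Gamma^{-l}\in\cM$ for all $l\ge1$. Polynomials in $1/\Gamma$ with no constant term approximate both $1$ and $\Gamma$ locally uniformly. Hence $\cM$ is an algebra and $\Gamma\in\cM$. Differentiating \eqref{alg} at $\sigma=0$ then gives $Z\psi\in\cM$.

If $h\in\cM$ is real, then $(\pi,h):W\to B\times\R$ is accessible, since $\cM$ is an algebra. Case (i) of Step 1 would contradict the maximality of $k$. In case (ii), $h$ must be constant on each fiber, or we would get a chart with fewer components. So $h$ is basic. The claim follows by polarization and the chain rule.

\emph{Step 4: $r$ is basic.} The squared length of the orthogonal projection of the unit vector $\p_r$ onto the span of the $\nabla\pi_i$ equals $V\kappa$, where
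\[
\kappa=\sum_{i,l}\Gamma^{il}\,Z\pi_i\,Z\pi_l
\]
and $(\Gamma^{il})$ is the inverse of the matrix $(\Gamma(\pi_i,\pi_l))$. By Step 3, $\kappa$ is basic. We have
\begin{equation}\label{max}
V\kappa\le1\ \text{ on }W,\quad\text{with equality at the critical points of $r$ on the fibers.}
\end{equation}
Every fiber is compact and so has such critical points. Therefore $\kappa$ never vanishes, and $Z$ projects to a nonvanishing vector field on $B$.

If $k=1$, a component of a fiber is a closed surface transversal to the rays from the origin. Its radial projection is open and closed, hence all of $S^2$. This is impossible, because each $K_j$ lies in an open half-space bounded by a plane through the origin. Thus $k\ge2$.

After shrinking $B$, we can find basic functions $s=(s_1,\dots,s_{k-1})$ with independent differentials and $Zs=0$. Locally $s_1$ depends only on $\omega$, so $\p_r\log|\nabla s_1|^2=-2/r$. Moreover,
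\[
V\kappa=|\nabla s_1|^2\,\kappa/\Gamma(s_1,s_1).
\]
By \eqref{max}, at a critical point of $r$ on a fiber we have $V=1/\kappa$ and $\p_r\log(V\kappa)=0$. At such a point, therefore,
\[
\frac2r=\frac1\kappa\,Z\log\Big|\frac{\kappa}{\Gamma(s_1,s_1)}\Big| .
\]
The right-hand side is basic. So the maximum and the minimum of $r$ on each fiber coincide. Thus $r$ is basic, and $V\kappa\equiv1$ by \eqref{max}. In particular, $\chi(\pi)=V\kappa\chi(\pi)\in\cP$ for all $\chi\in C_0^\infty(B)$.

\emph{Step 5: construction of $b$.} Since $Zr=1/V\ne0$, the functions $(r,s)$ are local coordinates on $B$. Take a small coordinate box $I\times B'$ with compact closure in the coordinate patch. If a point of its preimage moves along its ray, then $s$ stays constant, and by properness the point cannot leave $W$ while $r\in I$. Hence, in each copy, that preimage is the product of $I$ and an open subset of $S^2$, and $s$ depends there only on $\omega$. Take $b=\chi_1(r)\chi_2(s)$ with nonzero $0\le\chi_1\in C_0^\infty(I)$ and $0\le\chi_2\in C_0^\infty(B')$. Choose $\chi_1$ to be positive exactly on an interval, and rename that interval $I$. \qed

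\section{The inverse problem}\label{sec_inverse}

\subsection{An intertwining operator}
Let $b$ be as in Proposition~\ref{pr_static}, and set
\[
O_j=I\times\Sigma_j,\qquad H^p=-\Delta+q^p,\qquad R^p(\tau)=(H^p+\tau^2)^{-1}.
\]
We use Tataru's unique continuation theorem in the following form, see \cite{Ta} and \cite[Ch.~3]{KKL}. Let $O\subset\R^3$ be open. If $v\in H^1_{\rm loc}$ solves $v_{tt}+H^pv=0$ and vanishes on $(-T,T)\times O$, then $v=0$ where $|t|+\dist(x,O)<T$. It implies the approximate controllability statement
\begin{equation}\label{control}
\overline{\operatorname{span}}\,\Big\{\frac{\sin t\sqrt{H^p}}{\sqrt{H^p}}\,v:\ v\in L^2(O),\ |t|<T\Big\}=L^2\big(\{\dist(\cdot,O)<T\}\big).
\end{equation}
Indeed, one inclusion is the finite speed of propagation. If $v'$ is orthogonal to the left-hand side, then the wave with Cauchy data $(0,v')$ vanishes on $(-T,T)\times O$, and so $v'=0$ where $\dist(\cdot,O)<T$.

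Consider the following bounded self-adjoint operators on $L^2(O_j)$: multiplication by $r$, multiplication by $b$, and $bR^p(\tau)b$. Here $p\in\R$, and $\tau$ is so large that the Neumann series
\[
R^p(\tau)=\sum_{n\ge0}R(\tau)\big[(q-q^p)R(\tau)\big]^n
\]
converges in both media. Fix $\tau_0>\sqrt{C_q}$ and set $\xi=bR(\tau_0)\delta$. For every product $\mathsf T$ of these operators and every $\tau>\sqrt{C_q}$,
\begin{equation}\label{words}
R_1(\tau)b_1\mathsf T_1\xi_1=R_2(\tau)b_2\mathsf T_2\xi_2\qquad\text{on }Y_0 .
\end{equation}
To prove this, expand the Neumann series. We get products $R(\tau_k)V_k\cdots V_1R(\tau_0)\delta$ in which either $V_i=b^lr^{l'}$ with $l\ge2$, or $V_i=q-q^p$ and $\tau_i=\tau_{i-1}$. In both cases $V_ie^{(\tau_i-\tau_{i-1})r}\in\cP$, by Proposition~\ref{pr_static} and \eqref{qp}. Now \eqref{words} follows from \eqref{chain}.

At $y=0$ and $\tau=\tau_0$, identity \eqref{words} reads $\langle\mathsf T_1\xi_1,\xi_1\rangle=\langle\mathsf T_2\xi_2,\xi_2\rangle$. The set of products is closed under taking adjoints, so $\mathsf T_1\xi_1\mapsto\mathsf T_2\xi_2$ extends to an isometry between the closed spans of these vectors. Extend it by zero on the orthogonal complement, which is invariant too. We obtain a partial isometry
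\[
Q:L^2(O_1)\to L^2(O_2),\qquad Q\mathsf T_1=\mathsf T_2Q .
\]
By the maximum principle $R(\tau_0)\delta>0$, so $\|\xi_1\|=\|\xi_2\|\ne0$. Hence $Q\ne0$, and both $O_j$ are nonempty.

\begin{lemma}\label{lem_U}
For each $p$ there is a bounded operator $U^p$ on $L^2(\R^3)$ such that $U^p\Phi(H_1^p)=\Phi(H_2^p)U^p$ for all bounded Borel functions $\Phi$. Moreover, $U^p=Q$ on $L^2(O_1)$ and $(U^p)^*=Q^*$ on $L^2(O_2)$.
\end{lemma}

\begin{proof}
The operator $Q$ intertwines the multiplications by $b$, and $b>0$ on $O$. So it intertwines the compressions of $R^p(\tau)$ to $L^2(O_j)$ for large $\tau$. A measure is determined by its Stieltjes transform, so the same holds for the compressions of every $\Phi(H^p)$. Define
\[
U^p\sum_i\Phi_i(H_1^p)v_i=\sum_i\Phi_i(H_2^p)Qv_i,\qquad v_i\in L^2(O_1).
\]
Expanding the squared norm shows that the right-hand side has the same norm as $\sum\Phi_i(H_1^p)Q^*Qv_i$. The projection $Q^*Q$ commutes with the compressions, so this last sum is orthogonal to $\sum\Phi_i(H_1^p)(1-Q^*Q)v_i$. Thus $U^p$ is a well defined contraction. Its domain is dense by \eqref{control}. The same construction applied to $Q^*$ gives the adjoint.
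\end{proof}

\subsection{The structure of the intertwining operator}

\begin{proposition}\label{pr_structure}
The operator $U=U^p$ does not depend on $p$. Each copy of $\R^3$ has cylindrical coordinates $(z,\varphi)$, centered at the origin, with $z=(z_1,z_2)\in(0,\infty)\times\R$ and $\varphi\in S^1$, in which
\[
(Uv)(z,\cdot)=\su\,v(z,\cdot).
\]
Here $\su\ne0$ is a bounded operator on $L^2(S^1)$. It commutes with $\p_\varphi^2$, and
\begin{equation}\label{circle}
\su\,q_1^p(z,\cdot)=q_2^p(z,\cdot)\,\su\qquad\text{for all }z,\ p .
\end{equation}
\end{proposition}

\begin{proof}
Fix $p$ for now and write $U=U^p$. Call a pair of real Borel functions $(\psi_1,\psi_2)$ \emph{matched} if $U\Phi(\psi_1)=\Phi(\psi_2)U$ for all bounded Borel $\Phi$. A pair of sets is matched if their indicator functions are. Borel functions of finitely many matched functions are matched, and so are pointwise limits of matched functions.

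Two open sets $O_1'$, $O_2'$ are matched exactly when $U$ maps $L^2(O_1')$ into $L^2(O_2')$ and $U^*$ maps $L^2(O_2')$ into $L^2(O_1')$. By \eqref{control}, their $T$-neighborhoods are then matched for every $T$. If only one of the two sets were empty, letting $T\to\infty$ would give $U=0$. Thus
\begin{equation}\label{dist}
\begin{gathered}
\text{matched open sets are both empty or both nonempty,}\\
\text{and in the second case the distances to them are matched.}
\end{gathered}
\end{equation}

\emph{The axis.} For every open interval $I'\subset I$, the sets $I'\times\Sigma_j$ are matched, because $Q$ intertwines the multiplications by $r$. Shrink $I'$ to a point $\rho\in I$. By \eqref{dist}, the functions
\[
\dist(x,\rho\Sigma_j)^2=r^2+\rho^2-2\rho h_j(x),\qquad h_j(x)=\sup_{\omega\in\Sigma_j}x\cdot\omega,
\]
are matched. Using two values of $\rho$, we see that $r$ and $h$ are matched.

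The function $h_j$ is convex and positively homogeneous. It takes negative values, since a plane separates $K_j$ from the origin. By strict convexity of the unit ball, it attains its minimum $\lambda_j<0$ over that ball at a single point $e_j$, and $|e_j|=1$. Let $\lambda=\min(\lambda_1,\lambda_2)$. The open sets
\[
\{|r-1|<\delta,\ h_j<(\lambda+\delta)r\}
\]
are matched, and one of them is nonempty. By \eqref{dist}, both are nonempty for every $\delta>0$. Hence $\lambda_1=\lambda_2$, and these sets shrink to $e_j$ as $\delta\to0$. It follows that the functions $|x-e_j|$ are matched.

Take cylindrical coordinates with $z_2=x\cdot e_j$ and $z_1=(r^2-z_2^2)^{1/2}$. Both functions are matched. An operator which commutes with all bounded functions of $z$ is decomposable. So $(Uv)(z,\cdot)=\su(z)v(z,\cdot)$ for a measurable family of contractions $\su(z)$ on $L^2(S^1)$.

\emph{The family is constant.} Set $L_j=-z_1^{-2}\p_\varphi^2+q_j^p(z,\cdot)$. Let $\chi(z)$, $\chi'(z)$ be real test functions, and let $\eta,\eta'\in C^\infty(S^1)$. The identity $\langle UH_1^p(\chi\eta),\chi'\eta'\rangle=\langle U(\chi\eta),H_2^p(\chi'\eta')\rangle$ becomes
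\[
\int\langle\su\eta,\eta'\rangle(\chi\Delta\chi'-\chi'\Delta\chi)\,z_1\,\d z
+\int\big(\langle\su L_1\eta,\eta'\rangle-\langle\su\eta,L_2\eta'\rangle\big)\chi\chi'\,z_1\,\d z=0 .
\]
The first integral is antisymmetric in $(\chi,\chi')$ and the second is symmetric, so both vanish. For $\chi'=z_i\chi$, the first one is $\int\langle\su\eta,\eta'\rangle\,\p_{z_i}(z_1\chi^2)\,\d z$. Squares span the test functions, so $\su(z)$ is almost everywhere equal to a fixed operator $\su\ne0$.

The second integral now gives $\langle\su L_1\eta,\eta'\rangle=\langle\su\eta,L_2\eta'\rangle$ for all $z$. For large $|z|$ the potentials vanish, so $\su$ commutes with $\p_\varphi^2$. Then \eqref{circle} follows for our $p$.

\emph{Independence of $p$.} The axes depend only on $\Sigma_j$, so we can use the same coordinates for all $p$. All $U^p$ agree on $L^2(O_1)$, and $O_1$ contains the product of an open set of points $z$ and an arc $J\subset S^1$. The difference of two of the operators $\su$ therefore vanishes on $L^2(J)$. It also commutes with the projections onto the eigenspaces of $\p_\varphi^2$. These map $L^2(J)$ onto the eigenspaces, since no eigenfunction vanishes on $J$. So the difference is zero.
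\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
If $f_2(x,u)=f_1(\gamma x,u)$, then $w_2(t,x)=w_1(t,\gamma x)$, and the echoes agree.

Conversely, assume $\Lambda_{f_1}=\Lambda_{f_2}$. Let $\mathsf k(\varphi,\varphi')$ be the Schwartz kernel of the operator $\su$ in Proposition~\ref{pr_structure}. It is a nonzero distribution on the torus, and
\[
(\p_\varphi-\p_{\varphi'})(\p_\varphi+\p_{\varphi'})\mathsf k=0 .
\]
If $(\p_\varphi+\p_{\varphi'})\mathsf k=0$, then $\supp\mathsf k$ is a union of circles $\varphi'=\varphi+c$. Otherwise the support of $(\p_\varphi+\p_{\varphi'})\mathsf k$ is a nonempty union of circles $\varphi'=-\varphi+c$. In both cases $\supp\mathsf k$ contains a whole circle $\varphi'=\pm\varphi+c$.

By \eqref{circle}, the function $q_2^p(z,\varphi)-q_1^p(z,\varphi')$ annihilates $\mathsf k$, so it vanishes on that circle. Thus $q_2^p=q_1^p\circ\gamma$ for all $p$, with one and the same $\gamma\in O(3)$. By \eqref{qp}, $\p_uf_2(x,u)=\p_uf_1(\gamma x,u)$ for all $x$ and $u$. Since $f_j(x,0)=0$, the theorem follows.
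\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_source}]
The difference $w_1-w_2$ solves the free wave equation in the connected set $\R^3\setminus K$. By Holmgren's theorem, (D) holds with $Y_0=\{r<r_0\}$. By \eqref{words}, for all $v\in L^2(O_1)$ and $\tau>\sqrt{C_q}$,
\[
R_1(\tau)b_1Q^*Qv=R_2(\tau)b_2Qv\qquad\text{on }Y_0 .
\]
By Lemma~\ref{lem_U}, this says that $(U^*U-U)R_1(\tau)b_1v=0$ on $Y_0$. The functions $R_1(\tau)b_1v$ span a dense subspace of $L^2(\R^3)$, by \eqref{control}. Hence every function in the range of $U^*U-U$ vanishes on $Y_0$. By Proposition~\ref{pr_structure}, $U$ commutes with dilations, so $U=U^*U$.

Now $U^*U$ commutes with $q_1^p$, by \eqref{circle} and its adjoint. Therefore $q_2^pU=Uq_1^p=q_1^pU$. This means that the empty set is matched with the open set $\{q_1^p\ne q_2^p\}$. By \eqref{dist}, $q_1^p=q_2^p$ for all $p$, and so $f_1=f_2$.
\end{proof}

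\begin{proof}[Proof of Theorem~\ref{thm_back}]
Fix $u$, and consider the polynomials
\[
P_l(x)=\int|x-y|^{2l}\big(f_1(y,u)-f_2(y,u)\big)\,\d y,\qquad l\ge0 .
\]
By Theorem~\ref{thm_main}, for each $x_0\in Y$ the two media differ by an isometry fixing $x_0$. Hence $P_l$ vanishes on $Y$, and by analyticity on the whole sphere. We have $\Delta P_l=2l(2l+1)P_{l-1}$, and $P_0$ is constant. By induction and the maximum principle, all $P_l$ vanish identically. Summing the exponential series, we find that the convolution of $(f_1-f_2)(\cdot,u)$ with $e^{-|x|^2}$ is zero. Thus $f_1=f_2$.
\end{proof}

\section{Remarks}\label{sec_remarks}
We do not need \eqref{eq} to be globally solvable. The proof uses only the pulse trains of Proposition~\ref{pr_av}. They have a small $L^1$ norm, and the corresponding solutions exist for as long as required.

If $f$ is a polynomial in $u$, then inputs of small amplitude are enough. Indeed, for a pulse train $g$ of sufficiently small $L^1$ norm, the iteration in the appendix shows that $\Lambda_f(sg)$ is holomorphic in $|s|<2$. It is thus determined by small real $s$.

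Oddness is used only to find terms which vanish at $u=0$. Our theorems also hold for $f=q(x)u+\alpha(x)u^n$ with any integer $n\ge3$, the same in both media. Set $V=r^{1-n}\alpha$ and $m=\int_0^rV\,\d\rho$. The derivatives $\p_p^lN_p|_{p=0}$ with $l=n,n-1,n-2$ show that $\cN$ contains $V/r$, $Vu$, and a term $N$ with $\p_uN=rVu$. As in Lemma~\ref{lem_first}, Lemma~\ref{lem_shift} gives $Vm^k/r\in\cN$, and then $Vm^ku\in\cN$, for all $k$. The rest of the proof applies with $q^p=q+pV$.

Our results concern uniqueness only. The proof uses arbitrarily long recordings and interactions of arbitrarily high order, and it gives no stability estimate. We do not know whether Theorem~\ref{thm_main} holds for odd $f$ outside the classes (P) and (S), or for general $f$ which are not odd. The proof says nothing about two linear media, because then all the potentials \eqref{qp} vanish. The curvature of the incident fronts is used in Step 4 of section~\ref{sec_static}, so a plane wave would require an additional argument.

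\section{Discussion}\label{sec_discussion}
That a nonlinearity can help with an inverse problem was shown by Kurylev, Lassas and Uhlmann \cite{KLU}. Their method recovers Taylor coefficients of $f$ \cite{LUW,CLZ} and linear potentials \cite{FO}, from sources and receivers filling an open set. Recovery away from $u=0$ was studied by Kian \cite{Ki} through linearization at nonzero solutions, and in \cite{SS0,SS,NS} through nonlinear geometric optics.

Several papers reduce the output. Besides \cite{Tz,NOT}, Lassas, Liimatainen, Potenciano-Machado and Tyni \cite{LLPT} recover the coefficient of a power nonlinearity from a scalar functional of the solution. Salo and Tzou \cite{ST} treat elliptic equations with measurements at one point. In these works the input is still an arbitrary function on an open set or on the boundary. Theorem~\ref{thm_main} reduces the input to a point as well.

For linear media, Rakesh \cite{Ra} studied a single coincident source and receiver under symmetry or ordering assumptions on the coefficients. Rakesh and Uhlmann \cite{RU} proved uniqueness for point source backscattering when the difference of the potentials has controlled angular derivatives. Rakesh and Salo \cite{RS} determine a potential from two opposite plane waves. Klibanov, Li and Niu \cite{KLN} treat one point source in a model discretized in time. For the Kerr--Helmholtz equation, El Maddah, Lassas, Liimatainen, Pohjola and Tyni \cite{ELLPT} solved the backscattering and fixed angle problems. Their linear background is homogeneous and known, so the third linearization is a Fourier transform of the Kerr coefficient. In Theorems~\ref{thm_source} and~\ref{thm_back} the linear background is unknown, which is the main difficulty.

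Several of our tools come from control theory. Lemma~\ref{lem_pulses} is the classical relaxation by chattering controls. Lemma~\ref{lem_shift} is a form of the extension principle of Agrachev and Sarychev \cite{AS}. The generation of squared gradients by fast modulations has an analogue in the bilinear control of Schr\"odinger equations \cite{DN}. That equal input-output maps should lead to isomorphic state spaces is the theme of realization theory \cite{Su}. Section~\ref{sec_inverse} combines the Gelfand--Naimark--Segal construction with the use of domains of influence in Belishev's boundary control method \cite{Be,KKL}. The operator $U$ resembles the transplantation operators of spectral geometry \cite{Ber}. It need not be unitary, since the antenna cannot excite waves which break a symmetry of the medium fixing the origin.

\appendix
\section{Solvability and averaging}
We write functions in the variables $(\theta,x)$. With $\ell$ as in \eqref{kernel}, the retarded potential is
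\begin{equation}\label{retarded}
E\Psi(\theta,x)=\frac1{4\pi}\int\frac{\Psi(\theta-\ell,y)}{|x-y|}\,\d y
=\frac1{4\pi}\int_0^{2\pi}\!\int_0^1\!\int_0^\infty|y|\,\Psi(\theta-\ell,y)\,\d\ell\,\d s\,\d\varphi .
\end{equation}
Here $(\ell,s,\varphi)$ are prolate spheroidal coordinates of $y$ with foci $0$ and $x$. More precisely, $|y|=\ell/2+s|x|$, and $\varphi$ is the angle about the line through the foci. For $x=0$ they are polar coordinates, with $2s-1$ the cosine of the polar angle. If $\Psi$ vanishes for $|y|>\rho_0$, we get
\begin{equation}\label{basic}
\sup_x|E\Psi(\theta,x)|\le\frac{\rho_0}2\int_{-\infty}^\theta\sup_y|\Psi(\theta',y)|\,\d\theta' .
\end{equation}

The scattered wave is the continuous solution of
\begin{equation}\label{int}
w=-E\big[f(x,g(\theta)/r+w)\big]
\end{equation}
which vanishes for $\theta\ll0$. By \eqref{basic}, Picard iteration works here as for an ordinary differential equation. The solution is unique, and it continues in $\theta$ for as long as it stays bounded. Suppose $|g|\le C_0$ and $g=0$ for $\theta<\theta_0$. While $|w|\le1$, we have $|f(x,g/r+w)|\le C(|g|+|w|)$, so Gronwall's inequality gives
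\begin{equation}\label{small}
|w|\le Ce^{C(\theta-\theta_0)}\|g\|_{L^1}.
\end{equation}
Hence, given $T'$, the solution exists in $\theta\le T'$ and satisfies $|w|\le1$ if $\|g\|_{L^1}$ is small enough. The next proposition derives a pulsed version of the equation for the zeroth harmonic in \cite[sec.~4]{SS}.

\begin{proposition}\label{pr_av}
Let $M_i=a_i(\theta)N_{p_i}$ with separated $a_i\ge0$, and fix $g_0$ and $T'$. For small $\eps\in\R^{k+1}$, equation \eqref{formal} has a solution $u=\eps_0g_0/r+w$ in $\theta\le T'$, with $w$ continuous in $(\theta,x)$ and smooth in $\eps$. If all $\eps_i\ge0$, there are inputs in $C_0^\infty(\R)$, independent of $f$, whose scattered waves $w_n$ exist in $\theta\le T'$ and converge pointwise to $w$.
\end{proposition}

\begin{proof}
Write \eqref{formal} as an integral equation like \eqref{int} on $C([\theta_0,T']\times K)$, where $\theta_0$ precedes the supports of $g_0$ and the $a_i$. By \eqref{basic}, the operator $1+Eq$ is invertible. The implicit function theorem gives $w$ on $K$, with $|w|\le1$ for small $\eps$, and the integral equation gives it elsewhere.

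Divide the line into intervals of length $1/n$. On each of them, let $g_n=p_i$ on a subinterval whose length is the integral of $\eps_ia_i$ over that interval, for $i=1,\dots,k$, and let $g_n=0$ on the rest. Smooth the jumps on a set whose measure tends to zero. Then $g_n$ is uniformly bounded, $\|g_n\|_{L^1}=O(|\eps|)$ for large $n$, and
\begin{equation}\label{young}
\int\Phi(\theta,g_n(\theta))\,\d\theta\to\int\Big(\Phi(\theta,0)+\sum_i\eps_ia_i(\theta)\big[\Phi(\theta,p_i)-\Phi(\theta,0)\big]\Big)\d\theta
\end{equation}
on bounded intervals, for every continuous $\Phi$. Use the inputs $\eps_0g_0+g_n$. By \eqref{small}, their scattered waves exist in $\theta\le T'$ and satisfy $|w_n|\le1$. Set
\[
\Psi_n=f(x,u+g_n/r)-f(x,u)-\sum_i\eps_ia_iN_{p_i}(x,u).
\]
Subtracting the integral equations, we get
\[
|w_n-w|\le|E\Psi_n|+CE\big(1_K|w_n-w|\big).
\]
Apply \eqref{young} to the integral in $\ell$ in \eqref{retarded}. By dominated convergence, $E\Psi_n\to0$ pointwise. By Fatou's lemma, the bounded function $d=\limsup|w_n-w|$ satisfies $d\le CE(1_Kd)$. Iterating this inequality and using \eqref{basic}, we conclude that $d=0$.
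\end{proof}

\end{document}
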